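\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb}
\title{Periodic instantons and the conjecture of\\ Garland and Murray}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}{Theorem}
\newcommand{\R}{{\bf R}}
\newcommand{\g}{\mathfrak g}
\newcommand{\z}{\mathfrak z}
\newcommand{\n}{\mathfrak n}
\newcommand{\cO}{{\cal O}}
\newcommand{\cM}{{\cal M}}
\newcommand{\tM}{\widetilde{\cal M}}
\newcommand{\E}{{\cal E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hol}{{\rm Hol}}
\newcommand{\op}{{\rm op}}
\newcommand{\pf}{\noindent{\em Proof.}\ }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}
\maketitle

\begin{abstract}
We prove that framed periodic instantons of finite energy correspond
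bijectively to based holomorphic maps from the two-sphere to an orbit of the
loop group, for every compact connected structure group and every holonomy at
infinity. This is the full conjecture of Garland and Murray, half of which was
proved by Norbury. We also show that every finite energy periodic instanton or
monopole differs from a Dirac monopole by $O(r^{-2})$ at infinity, whatever
the symmetry breaking.
\end{abstract}

\section{Introduction}

A periodic instanton, or caloron, is a smooth connection $A$ on the trivial
$G$-bundle over $X=S^1\times\R^3$ such that
\[ F_A=-*F_A,\qquad \E(A)=\int_X|F_A|^2<\infty. \]
Here $G\subset U(n)$ is any compact connected Lie group,
$G^c\subset GL(n,{\bf C})$ is its complexification, and $|a|^2=\tr a^*a$.
After scaling we may take $S^1=\R/2\pi{\bf Z}$, with coordinate $\theta$, and
we orient $X$ by $d\theta\,dx_1dx_2dx_3$. The $d\theta$ component $\Phi$ of
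$A$ is the Higgs field. We use polar coordinates $(r,w)\in[0,\infty)\times S^2$
on $\R^3$ and call the circle $r=0$ the axis.

Following work of Nahm \cite{Nahm}, Garland and Murray \cite{GM} observed that
calorons are monopoles whose structure group is a loop group. Ordinary
monopoles are classified by rational maps to flag manifolds
\cite{DonNahm,JarEuc}. The analogy led to the conjecture that periodic
instantons are classified by based holomorphic maps from $S^2$ to an orbit of
the loop group. Norbury \cite{Nor} constructed an injection from the
holomorphic maps to the instantons. He left open whether it is onto, and
conjectured boundary conditions for finite energy instantons.

There has been progress on both questions. Charbonneau and Hurtubise
\cite{CH1,CH2} classified $SU(2)$ calorons with maximal symmetry breaking and
prescribed decay by bundles over ${\bf P}^1\times{\bf P}^1$, which is a form of
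the conjecture. Takayama \cite{Tak} gave the corresponding description of Nahm
data in higher rank. This approach rests on the Nahm transform, which is
confined to the classical groups. For general $G$ and maximal symmetry
breaking, Foscolo and Ross \cite{FR} constructed calorons by gluing. Cherkis,
Larra\'in-Hubach and Stern \cite{CLS} proved that, when the symmetry breaking
is maximal, a finite energy instanton is a Dirac monopole up to an error
$O(r^{-2})$. For arbitrary symmetry breaking Cherkis and Stern \cite{CS} proved
quadratic decay of the curvature and obtained an error $o(r^{-1})$. They asked
whether this weaker bound reflects a new phenomenon.

Theorem~\ref{th:based} below proves the conjecture of Garland and Murray for
every $G$ and every holonomy, assuming only finite energy.
Theorem~\ref{th:homeo} shows that the correspondence identifies the topology of
the moduli space and the energy. Theorem~\ref{th:asym} gives the optimal error
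$O(r^{-2})$ in all cases. It proves Norbury's boundary conditions, and answers
the question of Cherkis and Stern for calorons and monopoles. We do not treat
the Taub-NUT spaces that they also consider.

Radial scattering is due to Jarvis \cite{JarRad}. From \cite{Nor} we take the
K\"ahler geometry of Section~\ref{sec:kahler}, the approximate instanton and
its charge, the exhaustion by Dirichlet problems, and the proposal to invert
the construction by scattering. There the boundary conditions were to come
first. We reverse the order: scattering needs no rate of decay, and the
holomorphic data then determine the asymptotics. The second ingredient is a
correction of the approximate instanton by powers of $r$, in the spirit of
Simpson's model metrics \cite{Sim}. The decay argument that follows it
resembles that of Jacob and Walpuski on cylindrical ends \cite{JW}. We do not
use the theorems of \cite{Nor,CLS,CS}.

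\section{Loop groups.}\label{sec:loop}

The group $LG$ of smooth loops acts on connections over the circle by
$\gamma\cdot\xi=\gamma\xi\gamma^{-1}-\gamma'\gamma^{-1}$. Holonomy identifies
the orbits with the conjugacy classes of $G$. Let $T$ be a maximal torus, which
we may take to be diagonal. Each orbit contains a constant
$\xi\in\mathfrak t$ in the fundamental alcove, so that
\begin{equation}\label{eq:alcove}
\mbox{the eigenvalues of $\ad(i\xi)$ on $\g^c$ lie in $[-1,1]$.}
\end{equation}
Fix $\xi\in\mathfrak t$ satisfying (\ref{eq:alcove}) and write
$\cO=LG\cdot\xi=LG/Z$. The stabiliser $Z$ consists of the loops
$e^{-\theta\xi}ke^{\theta\xi}$ with $k\in G$ commuting with $e^{2\pi\xi}$. It
is a compact group with maximal torus $T$. The orbit is a K\"ahler manifold, as
we recall below. Let $\Hol$ be the space of holomorphic maps $f:S^2\to\cO$,
with the topology of smooth convergence on $S^2\times S^1$. Let $\Hol_*$ be the
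subspace of based maps, those with $f(\infty)=\xi$.

We say that a connection has {\em holonomy $\xi$ at infinity} if the conjugacy
class of its holonomy around $S^1\times\{x\}$ tends to that of $e^{-2\pi\xi}$
as $|x|\to\infty$. Every periodic instanton has this property for some $\xi$,
by Lemma~\ref{lem:hol}. Let $\tM$ be the set of periodic instantons with
holonomy $\xi$ at infinity, modulo gauge transformations equal to $1$ on the
axis. Each class has a unique representative in the radial gauge $A_r=0$. A
sequence converges in $\tM$ if these representatives converge smoothly on
compact sets and the energies converge to the energy of the limit. The group
$LG$ acts on $\tM$, and $\cM=\tM/LG$ is the unframed moduli space.

A {\em framing at infinity} is a radially parallel trivialisation over the
half-cylinder $w=\infty$ in which $\Phi\to\xi$ as $r\to\infty$. In other words
it identifies the limiting connection over one circle at infinity with $\xi$.
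Let $\cM_*$ be the set of isomorphism classes of framed periodic instantons.

\begin{thm}\label{th:based}
For every compact connected $G$ and every $\xi$ there is a natural
$Z$-equivariant bijection between

(i) the space $\Hol_*$ of based holomorphic maps $S^2\to LG\cdot\xi$, and

(ii) the moduli space $\cM_*$ of framed periodic instantons with holonomy $\xi$
at infinity.
\end{thm}

A framing is needed because $f$ and $k\cdot f$, for $k\in Z$, give gauge
equivalent instantons. Theorem~\ref{th:based} is a statement about sets. We
deduce it from the next two theorems, the first of which describes the
topology.

\begin{thm}\label{th:homeo}
Radial scattering defines an $LG$-equivariant homeomorphism $\tM\to\Hol$,
$A\mapsto f_A$, and hence a homeomorphism $\cM\cong\Hol_*/Z$. Moreover
\[ \int_X|F_A|^2=\int_{S^2}|df_A|^2. \]
\end{thm}

For $\kappa\in\mathfrak t$ with $e^{2\pi\kappa}=1$, let $\beta_\kappa$ be the
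$T$-connection over $S^2$ with curvature $\frac12\kappa\,{\rm vol}_{S^2}$. The
Dirac monopole of charge $\kappa$ is the anti-self-dual connection
\[ B=\beta_\kappa+\Big(\xi-\frac{\kappa}{2r}\Big)d\theta. \]

\begin{thm}\label{th:asym}
Let $A$ be a finite energy anti-self-dual connection on a $G$-bundle over the
region $r\geq R$ of $X$, and let $\xi$ be its holonomy at infinity. There is a
charge $\kappa$ and, for large $r$, a gauge in which
\[ A=B+a,\qquad |\nabla_B^l\,a|=O(r^{-2-l})\quad\mbox{for all }l\geq0, \]
with respect to the Euclidean metric.
\end{thm}

The exponent is optimal, as one sees by translating a Dirac monopole. In this
gauge $\Phi-\xi=-\kappa/2r+a_\theta$. Hence $|\Phi-\xi|=O(r^{-1})$, while
$\nabla(\Phi-\xi)$ and the angular derivatives of $|\Phi-\xi|$ are $O(r^{-2})$.
These are the conditions conjectured in \cite[Section 6]{Nor}.

\subsection{The complex structure on an orbit.}

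The operator
\[ D=-i(\partial_\theta+\ad\xi) \]
on matrix-valued loops is a self-adjoint derivation with discrete spectrum, and
$(Dp)^*=-D(p^*)$. Its negative, zero and positive modes give a splitting
$L\g^c=\n^*\oplus\z^c\oplus\n$, where $\z$ is the Lie algebra of $Z$. The
identification $L\g/\z=L\g^c/(\z^c\oplus\n)$ defines the complex structure on
$\cO$, and the K\"ahler metric is $\langle|D|v,v\rangle_{L^2(S^1)}$. Thus $f$
is holomorphic when its local lifts $\gamma$ to $LG$ satisfy
$\gamma^{-1}\partial_{\bar w}\gamma\in\z^c\oplus\n$.

Put $\Sigma_R=[R,\infty)\times S^1$, with holomorphic coordinate
$z=e^{-r+i\theta}$. We call a function {\em subexponential} if it is
$O(e^{\delta r})$ for every $\delta>0$, uniformly in the other variables. For a
$G^c$-valued function we require this of its inverse too.

\begin{lemma}\label{lem:rigid}
Let $p$ be a continuous subexponential matrix-valued function on $\Sigma_R$
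with $(\partial_r+D)p=0$ in the interior. Then $p(R)$ has no negative modes and
$p(r)=e^{-(r-R)D}p(R)$. If $p$ is a subexponential $G^c$-valued function and
$p(R)$ is $G$-valued, then $p$ is independent of $r$ and lies in $Z$.
\end{lemma}
\pf The first statement follows by expanding in eigenvectors of $D$. In the
second case $p^{-1}$ solves the same equation, so neither $p(R)$ nor
$p(R)^*=p(R)^{-1}$ has negative modes. Hence $Dp(R)=0$. \qed

If $q(z)$ is holomorphic and $G^c$-valued, then $p=e^{ir\xi}q(z)e^{-ir\xi}$
solves $(\partial_r+D)p=0$. Suppose that $q$ is holomorphic at $z=0$ with
$q(0)=1$. Writing $q=\exp(zq_1(z))$ near $0$ and using (\ref{eq:alcove}), we
see that $p$ and $p^{-1}$ are bounded. So are the derivatives of $p$ with
respect to any smooth parameters in $q$.

\begin{lemma}\label{lem:fact}
Given a smooth family of loops $\gamma\in LG^c$, there is a smooth family of
solutions $p:\Sigma_R\to G^c$ of $(\partial_r+D)p=0$ with $\gamma\,p(R)\in LG$.
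The maps $p^{\pm1}$ and their derivatives in the parameters are bounded,
locally uniformly in the parameters.
\end{lemma}
\pf We may take $R=0$. The factorisation theorem \cite[Chapter 8]{PS} gives
$\gamma=\gamma_uq$, with $\gamma_u\in LG$ and $q$ the boundary value of a
holomorphic map from the disc to $G^c$, both depending smoothly on $\gamma$.
Choose an Iwasawa decomposition of $G^c$ whose solvable factor stays bounded,
element by element, under conjugation by $e^{ir\xi}$ for $r\geq0$. Write
$q(0)=kq_0$ accordingly, with $k\in G$. Then
$\gamma=(\gamma_uk)\,q_0\,(q(0)^{-1}q)$, and the last two factors extend to
bounded solutions. Take $p$ to be the inverse of their product. \qed

\section{Instantons and Hermitian metrics.}\label{sec:kahler}

Put $Y_R=S^2\times\Sigma_R$. For $R>0$ this is the region $r\geq R$ of $X$,
while connections over $X$ pull back to smooth connections over $Y_0$. Dividing
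the Euclidean metric by $r^2$ gives the K\"ahler metric
\begin{equation}\label{eq:met}
 g_{S^2}+\frac{dr^2+d\theta^2}{r^2},
\end{equation}
with holomorphic coordinates $(w,z)$. The anti-self-dual equations become
\begin{equation}\label{eq:asd}
 [\nabla_{\bar w},\nabla_r-i\nabla_\theta]=0,\qquad \Lambda F_A=0.
\end{equation}
A connection satisfying the first equation is called integrable.

From now on norms refer to (\ref{eq:met}) unless we call them Euclidean. If the
derivatives of all orders of an $m$-form are $O(r^{a})$, then its $l$th
Euclidean derivative has Euclidean norm $O(r^{a-m-l})$. Local estimates are
made on unit balls in the universal cover $S^2\times{\bf H}^2$, which is
homogeneous. We write $\Delta=\nabla^*\nabla$, so $\Delta b=-r^2b''$ for a
function $b(r)$.

For a complex gauge transformation $c$, let $c\cdot A$ be the unitary
connection with $\bar\partial_{c\cdot A}=c\,\bar\partial_Ac^{-1}$. It is
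isomorphic to the Chern connection of the metric $h=c^*c$ on the holomorphic
bundle defined by $A$. That connection has curvature
$F_h=F_A+\bar\partial_A(h^{-1}\partial_Ah)$. We use three known results, in the
first two of which $A$ is integrable.

\begin{itemize}
\item[(D)] Over a compact K\"ahler manifold with non-empty boundary there is a
unique smooth $h$ with $\Lambda F_h=0$ and $h=1$ on the boundary
\cite[Theorem 1]{DonBou}. It is the limit of a heat flow starting at $1$. This
flow preserves $\exp(i\g)$, so $h$ takes its values there.
\item[(BS)] If $\Lambda F_h=0$ on a unit ball, then bounds on $\log h$, and on
$F_A$ and its covariant derivatives, give bounds on all covariant derivatives
of $h$ on any smaller ball \cite[Proposition 1]{BS}, \cite[Theorem C.1]{JW}.
\item[(U)] Let $p>2$. An anti-self-dual connection of class $W^{1,p}_{loc}$
becomes smooth after a gauge transformation of class
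$W^{2,p}_{loc}\subset C^0$. A sequence of anti-self-dual connections with
curvature locally bounded in $L^p$ has a subsequence that converges smoothly on
compact sets, modulo gauge. Small energy on a ball bounds the curvature and all
its derivatives on a smaller ball by a multiple of $\|F\|_{L^2}$. See
\cite{Uhl,DK,Weh}.
\end{itemize}

\begin{lemma}\label{lem:comp}
Let $A$ be integrable and $\Lambda F_h=0$. Let $b(r)\geq0$ satisfy
$-r^2b''\geq2\|\Lambda F_A\|_\op$. Then $\|\log h\|_\op\leq b$ in either of the
following cases.

(i) The domain is $0<r_1\leq r\leq r_2$, and $\|\log h\|_\op\leq b$ on its
boundary.

(ii) The domain is $r>R\geq0$, the metric $h$ is subexponential, and $h\to1$
uniformly as $r\to R$.
\end{lemma}
\pf (i) By adding $\epsilon\sqrt r$ to $b$ we may assume that the differential
inequality is strict. A non-vanishing holomorphic section $v$ of a Hermitian
bundle satisfies
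\[ \Delta\log|v|^2\leq2\langle i\Lambda Fv,v\rangle/|v|^2, \]
with equality where $\nabla v=0$. Suppose that $\log(|v|_h^2/|v|^2)-b$ has a
positive maximum at a vector $v$, necessarily over an interior point. Extend
$v$ holomorphically with $\nabla_Av=0$ at that point. There
$\Delta\log(|v|_h^2/|v|^2)\leq2\|\Lambda F_A\|_\op<\Delta b$, which is
impossible at a maximum. So $h\leq e^b$. Exchanging the two metrics gives
$h\geq e^{-b}$.

(ii) Apply (i) to $b+\epsilon(1+r)$, with $r_1$ close to $R$ and $r_2$ large.
Then let $\epsilon\to0$. \qed

\subsection{Approximate instantons.}

Let $Q$ be a principal $Z$-bundle over $S^2$, with a connection $\beta$ and a
$(0,1)$-form $\eta$ taking values in $Q\times_Z\n$. Since $Z$ acts on the
trivial $G$-bundle over $\Sigma_R$ preserving $\xi\,d\theta$, these data define
a $G$-bundle over $Y_R$ with the connection
\begin{equation}\label{eq:A1}
 A_1=\xi\,d\theta+\beta+\eta_r-\eta_r^*,\qquad \eta_r=e^{-(r-R)D}\eta.
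\end{equation}
It is integrable because $(\partial_r+D)(\beta^{0,1}+\eta_r)=0$.

A holomorphic map $f$ supplies such data, with $R=0$. Take $Q$ to be the bundle
of lifts $\gamma$ of $f$ to $LG$, and put
\begin{equation}\label{eq:MC}
 \gamma^{-1}d_{S^2}\gamma=\beta+\eta-\eta^*.
\end{equation}
Regard the local lifts $\gamma$ as gauge transformations independent of $r$.
They carry (\ref{eq:A1}) to a globally defined connection $A_1(f)$ on the
trivial bundle over $Y_0$. This is the approximate instanton of \cite{Nor}.

\begin{lemma}\label{lem:A1}
The connection form $A_1(f)$ and all its derivatives are $O(r)$ as $r\to0$, and
\[ \int_{Y_0}\tr F_{A_1}\wedge F_{A_1}=\int_{S^2}|df|^2. \]
\end{lemma}
\pf The form is smooth on $Y_0$, and by (\ref{eq:MC}) its components along
$S^2$ vanish at $r=0$. Since $|d\theta|=r$, the first claim follows.

For the second, $F_{r\theta}=0$, so only the mixed part of the curvature
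contributes. With $v=\eta-\eta^*$, this part is
$dr\wedge\partial_r(e^{-r|D|}v)+d\theta\wedge iD(e^{-r|D|}v)$. It is
anti-self-dual by integrability. The integral is therefore
\[ \int_{S^2}\int_0^\infty2\,\big\||D|e^{-r|D|}v\big\|^2_{L^2(S^1)}\,dr
 =\int_{S^2}\langle|D|v,v\rangle. \]
\qed

At infinity $\Lambda F_{A_1}$ tends to $\Lambda F_\beta$, which is usually not
zero. We now remove this error.

\begin{lemma}\label{lem:A0}
There is a charge $\kappa$, an identification of $Q$ with the $Z$-bundle
induced by that of $\beta_\kappa$, and a section $\sigma$ of $Q\times_Zi\z$
with the following property. Let $c$ be a complex gauge transformation with
\[ c=1\quad(r\leq R+1),\qquad c=r^{-i\kappa/2}e^{\sigma}\quad(r\geq R+2). \]
Then $A_0=c\cdot A_1$ differs from the Dirac monopole $B$ by $O(e^{-\delta r})$,
together with all derivatives, for some $\delta>0$.
\end{lemma}
\pf The bundle $Q$ reduces to the identity component of $Z$, and $\beta$ makes
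its complexification holomorphic. By Grothendieck's theorem \cite{Gro}, a
holomorphic principal bundle over ${\bf P}^1$ with connected reductive group
reduces to a maximal torus. So the complexification of $Q$ is isomorphic to the
holomorphic bundle defined by some $\beta_\kappa$. The polar decomposition of
an isomorphism gives the identification and $\sigma$, with
$e^\sigma\cdot\beta=\beta_\kappa$.

Conjugation by $r^{-i\kappa/2}$ adds $i\kappa/2r$ to
$\partial_r-i(\partial_\theta+\xi)$. So
$\bar\partial_{A_0}=\bar\partial_B+c\,\eta_rc^{-1}$ for $r\geq R+2$. The last
term decays exponentially, since $\eta$ has only positive modes and $c^{\pm1}$
grow polynomially. \qed

We fix such a $c$ by cutting off the two exponents. Suppose that $R>0$ or that
$A_1=A_1(f)$. The lemmas show that $F_{A_0}$, $F_{A_1}$ and $A_0-A_1$ are
bounded with all their derivatives. They also show that
$|\Lambda F_{A_0}|\leq Cr(1+r)^{-2}$. Differentiating twice, we find that for a
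large constant $C$ the bounded function
\begin{equation}\label{eq:barrier}
 b(r)=C\Big(\frac r{1+r}\Big)^{7/8}\quad\mbox{satisfies}\quad
 -r^2b''\geq2\|\Lambda F_{A_0}\|_\op.
\end{equation}

\section{Scattering}\label{sec:scat}

In this section $A$ is either a finite energy anti-self-dual connection over
$Y_R$ with $R>0$, or a periodic instanton pulled back to $Y_0$.

\begin{lemma}\label{lem:hol}
The Euclidean norms of $F_A$ and of all its covariant derivatives tend to zero
at infinity. The conjugacy class of the holonomy $M(x)$ around
$S^1\times\{x\}$ has a limit as $|x|\to\infty$. Both convergences are uniform
over any family for which $\int_{r>\rho}|F_A|^2\to0$ uniformly as
$\rho\to\infty$.
\end{lemma}
\pf All norms in this proof are Euclidean. The first claim follows from (U).
For a character $\chi$ of $G$, the function $\varphi=\chi(M)$ satisfies
$|d\varphi|\leq C\int_{S^1}|F_A|\,d\theta$. So $d\varphi$ is bounded and square
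integrable. The Sobolev inequality on an exterior domain in $\R^3$ gives a
constant $\varphi_\infty$ with
\[ \|\varphi-\varphi_\infty\|_{L^6(r>\rho)}\leq C\|d\varphi\|_{L^2(r>\rho)}, \]
where $C$ is independent of $\rho$. Since $\varphi$ is Lipschitz, it tends to
$\varphi_\infty$ uniformly. Finitely many characters separate the conjugacy
classes, which form a compact space, and the lemma follows. \qed

Let $\xi$ be the holonomy of $A$ at infinity. A {\em scattering frame} over a
half-cylinder $\{w\}\times\Sigma_R$ is a $G^c$-frame $g$ with three properties:
\begin{itemize}
\item[(a)] in the frame $g$, the operator $\nabla_r-i\nabla_\theta$ is
$\partial_r-i(\partial_\theta+\xi)$;
\item[(b)] relative to unitary frames, $g$ is subexponential;
\item[(c)] $g$ is a $G$-frame at $r=R$.
\end{itemize}
By Lemma~\ref{lem:rigid}, any two differ by an element of $Z$. This holds even
if they are only assumed to be continuous at $r=R$.

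\begin{prop}\label{prop:frames}
Each point of $S^2$ has a neighbourhood $U$ over which there is a smooth family
of scattering frames $g$, with $g$ and $g^{-1}\nabla_{\bar w}g$ subexponential
uniformly on $U$.
\end{prop}
\pf {\em Step 1: a gauge at infinity.} Let $U$ be a small disc and work in a
radial gauge over $U\times\Sigma_R$. Call a function {\em tame} if it and each
of its derivatives in $w,r,\theta$ grow at most polynomially in $r$. We have
$\partial_rA=\iota_{\partial_r}F_A$, so Lemma~\ref{lem:hol} and induction on
the number of derivatives show that $A$ is tame. The same induction shows that
parallel transport by a tame unitary connection is tame.

Let $v$ be parallel transport in the $\theta$ direction, starting at
$\theta=0$, so that $v(\theta+2\pi)=v(\theta)M$. Since
$\partial_r\Phi=F_{r\theta}\to0$, we have $\partial_rv\to0$ for
$0\leq\theta\leq2\pi$. In particular $\partial_rM\to0$.

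For large $r$, the holonomy $M$ lies in a tubular neighbourhood of the
conjugacy class of $M_\infty=e^{-2\pi\xi}$. The normal space to this class at
$M_\infty$ corresponds to the elements of $\g$ commuting with $M_\infty$. So we
can write
\[ M=kM_\infty e^mk^{-1},\qquad [m,M_\infty]=0,\qquad m\to0, \]
where $kM_\infty k^{-1}$ is the nearest point of the class. Choose $k$ smoothly
on one slice $r={\rm const}$, and extend it in $r$ as the horizontal lift of
that point to $G$. Then $k$ and $m$ are tame, and $\partial_rk$ and
$\partial_rm$ tend to zero.

The frame $vk\,e^{-\theta m/2\pi}e^{\theta\xi}$ is periodic in $\theta$. In this
frame $A$ is tame, $A_r\to0$, and
\[ \Phi=\xi-\frac1{2\pi}e^{-\theta\xi}me^{\theta\xi}. \]
Also $\partial_\theta A_r=\partial_r\Phi+[A_r,\Phi]-F_{r\theta}\to0$. Condition
(a) now reads
\[ (\partial_r+D+\alpha)g=0,\qquad \alpha=A_r-i(\Phi-\xi), \]
where $\alpha$ is tame and tends to zero in $H^1(S^1)$, uniformly on $U$.

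{\em Step 2: solutions near infinity.} Cut off $\alpha$ so that it is defined
and small for all $r\in\R$ and is unchanged for $r\geq R_1$, with $R_1$ large.
Let $\Pi$ be the projection onto $\z^c=\ker D$. Let $2\delta_0$ be the distance
from $0$ to the rest of the spectrum of $D$. For $0\leq\delta\leq\delta_0$ put
\[ \|y\|_\delta=\sup_re^{-\delta|r|}\|y(r)\|_{H^1(S^1,\g^c)} \]
on continuous functions of $r$. Let $K$ be convolution in $r$ with the kernel
equal to $e^{-rD}$ on positive modes for $r>0$, to $-e^{-rD}$ on negative modes
for $r<0$, and to zero otherwise. This kernel has norm at most
$e^{-2\delta_0|r|}$. So $K$ is uniformly bounded in all these norms, and
$(\partial_r+D)Ky=y-\Pi y$.

Put $s=Ky$ and $\phi(t)=(1-e^{-t})/t$, and consider the equation
\begin{equation}\label{eq:fixed}
 y=N(\alpha,y):=-e^{-s}\alpha e^s-(\phi(\ad s)-1)(y-\Pi y).
\end{equation}
The space $H^1(S^1)$ is an algebra. So when $\|\alpha\|_0$ is small,
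$N(\alpha,\cdot)$ preserves a small ball for $\|\cdot\|_0$. On that ball its
derivative has norm at most $\frac12$ for each $\|\cdot\|_\delta$. Let $y$ be
the fixed point. At each $r$, equation (\ref{eq:fixed}) gives
$\|y(r)\|\leq C\|\alpha(r)\|+\frac12\|y(r)\|$, so $y(r)\to0$.

Since $\partial_r+D$ is a derivation,
\[ e^{-s}(\partial_r+D+\alpha)e^s=\phi(\ad s)(y-\Pi y)+e^{-s}\alpha e^s=-\Pi y. \]
Let $\ell(r)\in Z^c$ solve $\ell'=(\Pi y)\ell$ with $\ell(R_1)=1$. Then
$g=e^s\ell$ satisfies (a) for $r\geq R_1$. It satisfies (b) because $s$ is
bounded and $\Pi y\to0$.

The $w$-derivatives of $\alpha$ may be unbounded, so the dependence on $w$ needs
an argument. First cut off $\alpha$ at large $r$ as well. Then $y$ is smooth in
$w$ by the implicit function theorem. Let $\partial^l$ be a derivative of order
$l$ along $U$. By (\ref{eq:fixed}), $(1-\partial_yN)\partial^ly$ is a sum of
products, with bounded coefficients, of derivatives of $\alpha$ and lower
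derivatives of $y$ and $Ky$. By induction, $\|\partial^ly\|_\delta$ is bounded
for every $\delta\in(0,\delta_0]$, independently of the second cut-off. As that
cut-off is removed the solutions converge in these norms, by the contraction
estimate. Hence $y$ is smooth in $w$, with subexponential derivatives.

The same then holds for $s$, and for $\ell$ by variation of constants. Elliptic
regularity makes $g$ smooth in all variables. Since $A_{\bar w}$ is tame,
$g^{-1}\nabla_{\bar w}g$ is subexponential.

{\em Step 3: the whole half-cylinder.} The frame $ge^{ir\xi}$ is holomorphic in
$z$. Use it to extend the bundle over $z=0$. This gives a smooth family of
holomorphic $G^c$-bundles over a closed disc. Such a bundle is trivial. Because
$\bar\partial$ has a right inverse on the disc, the implicit function theorem
extends a trivialisation smoothly to nearby parameters.

So, after shrinking $U$, there is a smooth family of holomorphic frames over the
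whole disc. Near $z=0$ they have the form $ge^{ir\xi}q(w,z)$, and we may
normalise them so that $q(w,0)=1$. Multiplying on the right by $e^{-ir\xi}$
gives frames over $\Sigma_R$ that satisfy (a). For large $r$ they equal
$g\,e^{ir\xi}qe^{-ir\xi}$, so the bounds of Step 2 persist by the remark before
Lemma~\ref{lem:fact}. Finally, that lemma achieves (c) while preserving (a) and
the bounds. \qed

The scattering frames thus form a smooth principal $Z$-bundle $Q$ over $S^2$.
In a local family of them write $\nabla_{\bar w}=\partial_{\bar w}+\zeta$. The
first equation of (\ref{eq:asd}) says that $(\partial_r+D)\zeta=0$. By
Lemma~\ref{lem:rigid},
\[ \zeta\,d\bar w=\beta^{0,1}+e^{-(r-R)D}\eta, \]
where $\beta$ is a connection on $Q$ and $\eta$ takes values in $Q\times_Z\n$.
The scattering frames therefore define an isomorphism $g_A$ of $G^c$-bundles,
which is subexponential and is unitary at $r=R$, such that
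\begin{equation}\label{eq:gA}
 A=g_A\cdot A_1.
\end{equation}

Suppose now that $A$ is a periodic instanton. The boundary values $\gamma$ of
the scattering frames at $r=0$ lie in $LG$, and we define
\[ f_A(w)=\gamma(w)\cdot\xi\in\cO. \]
At $r=0$ we have $\nabla_{\bar w}=\partial_{\bar w}$, so
$\gamma^{-1}\partial_{\bar w}\gamma=\zeta(0)\in\z^c\oplus\n$. Thus $f_A$ is
holomorphic, and $\beta$ and $\eta$ are given by (\ref{eq:MC}). In other words
$A=g_A\cdot A_1(f_A)$, where $g_A$ is now a complex gauge transformation of the
trivial bundle with $g_A=1$ at $r=0$. A gauge transformation of $A$ acts on
$f_A$ through its restriction to the axis. So we have an $LG$-equivariant map
$\tM\to\Hol$.

\begin{lemma}\label{lem:cont}
The map $A\mapsto f_A$ is continuous.
\end{lemma}
\pf Let $A_i\to A$ in $\tM$. Since the energies converge,
$\int_{r>\rho}|F_{A_i}|^2\to0$ uniformly in $i$, so Lemma~\ref{lem:hol} holds
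uniformly. In the proof of Proposition~\ref{prop:frames} we can then use the
same radii and polynomial bounds for all large $i$. We can also choose the
initial values of $k$ to converge. Hence $\alpha_i\to\alpha$ in the norms
$\|\cdot\|_\delta$ with $\delta>0$. The contraction estimate gives $y_i\to y$ in
these norms, and the uniform bounds on derivatives show that the frames of
Step 2 converge smoothly on compact sets. The trivialisation and the
factorisation in Step 3 depend continuously on their data. So the loops
$\gamma_i(w)$ converge smoothly. \qed

\section{Construction}\label{sec:cons}

\begin{prop}\label{prop:exist}
Every $f\in\Hol$ equals $f_A$ for some $A\in\tM$ with
$\E(A)=\int_{S^2}|df|^2$.
\end{prop}
\pf Let $A_1=A_1(f)$ and $A_0=c\cdot A_1$. Apply (D) to $A_0$ over
$1/N\leq r\leq N$, obtaining metrics $h_N$. Lemma~\ref{lem:comp} and
(\ref{eq:barrier}) give $\|\log h_N\|_\op\leq b$. By (BS), a subsequence
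converges smoothly on compact subsets of $r>0$. The limit $h$ satisfies
$\Lambda F_h=0$ and $\|\log h\|_\op\leq b$, and all its derivatives are
bounded. Near $r=0$ we have $b=O(r^{7/8})$, so interpolation on unit balls gives
\begin{equation}\label{eq:axis}
 |\nabla^l\log h|=O(r^{3/4})\quad\mbox{as }r\to0,\quad\mbox{for all }l\geq0.
\end{equation}
The connection $A=h^{1/2}\cdot A_0$ is anti-self-dual off the axis.

{\em Energy.} The forms $F_A$, $F_{A_1}$ and $a=A-A_1$ are bounded, and they are
$O(r^{3/4})$ as $r\to0$. The level set of $r$ has volume $8\pi^2/r$, and the
volume form is $r^{-2}dr\,d\theta\,{\rm vol}_{S^2}$. So $A$ has finite energy.
Since $a_\theta=O(1/r)$ at infinity, $A$ has the same holonomy there as $A_1$,
namely $\xi$.

The difference $\tr F_A\wedge F_A-\tr F_{A_1}\wedge F_{A_1}$ is the exterior
derivative of a Chern--Simons form bounded by
$C|a|(|F_A|+|F_{A_1}|+|a|^2)$. The integral of this form over a level set is
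$O(r^{1/2})$ as $r\to0$ and $O(r^{-1})$ as $r\to\infty$. By
Lemma~\ref{lem:A1},
\[ \E(A)=\int\tr F_A\wedge F_A=\int_{S^2}|df|^2. \]

{\em The axis.} By Lemma~\ref{lem:A1} and (\ref{eq:axis}), the Euclidean norms
of the connection form $A$ and of its first derivatives are $O(r^{-1/4})$ and
$O(r^{-5/4})$. The axis has codimension three, so $A\in W^{1,9/4}_{loc}(X)$. By
(U) there is a continuous gauge transformation $u$, smooth off the axis, such
that $A'=u\cdot A$ is a smooth periodic instanton. Let $u_0$ be the restriction
of $u$ to the axis.

If $\gamma$ is a local lift of $f$, then $uh^{1/2}c\,\gamma$ satisfies (a), (b)
and (c) for $A'$. It is continuous at $r=0$, with value $u_0\gamma$. It
therefore differs from a smooth scattering frame by an element of $Z$. Hence
$u_0$ is a smooth loop and $f_{A'}=u_0\cdot f$. The instanton
$u_0^{-1}\cdot A'$ has the required properties. \qed

\section{Bijection}\label{sec:bij}

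\begin{prop}\label{prop:inj}
The map $A\mapsto f_A$ is injective on $\tM$.
\end{prop}
\pf Let $A$ and $A'$ be in the radial gauge, with $f_A=f_{A'}$. Then
$A'=t\cdot A$, where $t=g_{A'}g_A^{-1}$ is subexponential and equals $1$ at
$r=0$. Apply Lemma~\ref{lem:comp}(ii) to $A$, with $h=t^*t$ and $b=0$. It shows
that $t$ is unitary. Both connections are in the radial gauge, so
$\partial_rt=0$. Thus $t=1$. \qed

\noindent{\em Proof of Theorem~\ref{th:homeo}.} The map $\tM\to\Hol$ is an
equivariant continuous bijection satisfying the energy identity, by
Lemma~\ref{lem:cont} and Propositions~\ref{prop:exist} and~\ref{prop:inj}. It
remains to show that the inverse $f\mapsto A_f$ is continuous. Let $f_i\to f$.
It suffices to find a subsequence along which $A_{f_i}\to A_f$.

The connections $A_1(f_i)$ converge to $A_1(f)$ smoothly on compact subsets of
$Y_0$. They satisfy the bounds of Lemma~\ref{lem:A1} uniformly, and
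$|\Lambda F_{A_1(f_i)}|\leq C\min(r,1)$. Write $A_{f_i}=g_i\cdot A_1(f_i)$ as in
(\ref{eq:gA}), and put $h_i=g_i^*g_i$. Lemma~\ref{lem:comp}(ii) gives
\[ \|\log h_i\|_\op\leq Cr^{7/8}, \]
with $C$ independent of $i$.

By (BS), a subsequence of the $h_i$ converges on $r>0$ to a solution
$h_\infty$ for $A_1(f)$ with the same bound. As in Proposition~\ref{prop:inj},
Lemma~\ref{lem:comp}(ii) shows that $h_\infty^{1/2}\cdot A_1(f)$ is gauge
equivalent to $A_f$ off the axis.

The estimate (\ref{eq:axis}) holds uniformly for the $h_i$. So the Euclidean
curvatures of the $A_{f_i}$ are bounded in $L^{9/4}_{loc}(X)$. By (U), after
passing to a subsequence, there are gauge transformations $u_i$ such that
$A_i'=u_i\cdot A_{f_i}$ converges smoothly on compact subsets of $X$. The limit
$A'$ is gauge equivalent to $A_f$ off the axis. It therefore has holonomy $\xi$
at infinity, and its energy is $\int|df|^2=\lim\E(A_i')$. Thus $A_i'\to A'$ in
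$\tM$.

Let $\gamma_i$ be the restriction of $u_i$ to the axis. By
Lemma~\ref{lem:cont}, $\gamma_i\cdot f_i=f_{A_i'}$ converges. The equation
\[ \partial_\theta\gamma_i=\gamma_if_i(\infty)-f_{A_i'}(\infty)\gamma_i \]
then bounds all derivatives of $\gamma_i$, so a subsequence converges to some
$\gamma\in LG$. Hence $A_{f_i}\to\gamma^{-1}\cdot A'$ in $\tM$. By
Lemma~\ref{lem:cont} again, the limit has holomorphic map $f$, so it is $A_f$.

Finally $\Hol/LG\cong\Hol_*/Z$, because $LG\to\cO$ has local sections. \qed

\section{Boundary conditions}\label{sec:bou}

Let $A$ be as in Section~\ref{sec:scat}. By (\ref{eq:gA}) and
Lemma~\ref{lem:A0} we have $A=(g_Ac^{-1})\cdot A_0$. The metric
\[ h=(g_Ac^{-1})^*(g_Ac^{-1}) \]
is subexponential, equals $1$ at $r=R$, and satisfies $\Lambda F_h=0$. By
Lemma~\ref{lem:comp}(ii) and (\ref{eq:barrier}), $\log h$ is bounded. By (BS),
so are all derivatives of $h$. This already shows that $F_A$ is bounded, which
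is quadratic decay in the Euclidean metric.

From now on $r$ is large, and derivatives are taken with the Dirac monopole
$B$. We have $\Lambda F_B=0$, and $A_0-B$ decays exponentially. The K\"ahler
identities therefore turn $\Lambda F_h=0$ into
\begin{equation}\label{eq:h}
 \Delta h=2i\Lambda(\bar\partial h\wedge h^{-1}\partial h)+O(e^{-\delta r}),
\end{equation}
where all derivatives of the error also decay exponentially.

\subsection{The Laplacian of a Dirac monopole.}

Let $\|s\|$ denote the $L^2$ norm over $S^2\times S^1$ of a section $s$ of the
endomorphism bundle, at a given $r$, using the fixed measure
$d\theta\,{\rm vol}_{S^2}$. A unit ball centred at radius $r_*\geq1$ wraps
around the circle $O(r_*)$ times. So the square of the $L^2$ norm of $s$ on
this ball is at most $C\int_{r_*/e}^{er_*}\|s\|^2\,dr/r$. The interior elliptic
estimate then gives, at radius $r_*$,
\begin{equation}\label{eq:ell}
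 |s|+|\nabla s|\leq C\sup_{r_*/e\leq r\leq er_*}\big(\|s\|+|\Delta s|\big).
\end{equation}

The endomorphism bundle is a sum of line bundles on which $-i\ad\kappa$ is an
integer $q$. Such a summand has degree $-q$ over $S^2$. Its Laplacian over
$S^2$ has eigenvalues $j(j+1)-q^2/4$, for $j=|q|/2,\,|q|/2+1,\dots$. When
$q\leq0$, the lowest eigenspace consists of the holomorphic sections. If
$\lambda$ denotes the eigenvalue of $D$, then on each joint eigenspace
\[ \Delta=-r^2\partial_r^2+L(r),\qquad
 L(r)=(r\lambda-q/2)^2+j(j+1)-q^2/4. \]

Let $V_j$ be the finite-dimensional space with $\lambda=0$ and the given $j$.
On it $L=j(j+1)$, and $V_0$ is the space of parallel sections. On the modes with
$\lambda\neq0$, the eigenvalues of $L(r)$ tend to infinity uniformly as
$r\to\infty$. So suppose that $s$ is orthogonal to $V_j$ for all $j<j_0$, where
$2j_0$ is a positive integer. Then for large $r$, wherever $\|s\|\neq0$,
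\begin{equation}\label{eq:ode}
 -r^2\|s\|''+j_0(j_0+1)\|s\|\leq\|\Delta s\|.
\end{equation}

\begin{lemma}\label{lem:lin}
Let $s$ be bounded and $\Delta s=O(r^{-a})$, where $a>0$ and
$2a\notin{\bf Z}$. Then
\[ s=\sum_{j<a}r^{-j}s_j+s',\qquad s_j\in V_j,\qquad
 |s'|+|\nabla s'|=O(r^{-a}). \]
\end{lemma}
\pf The component in $V_j$, for $j<a$, satisfies an ordinary differential
equation with homogeneous solutions $r^{-j}$ and $r^{j+1}$. Variation of
constants gives a particular solution that is $O(r^{-a})$, and boundedness
excludes $r^{j+1}$. For the remaining component use (\ref{eq:ode}), with $j_0$
the least half-integer greater than $a$. Comparison with $Cr^{-a}+\epsilon r$,
as $\epsilon\to0$, shows that its norm is $O(r^{-a})$. Since
$\Delta s'=\Delta s$, the pointwise bounds follow from (\ref{eq:ell}). \qed

\subsection{The rate of decay.}

\begin{lemma}\label{lem:decay}
$|\nabla h|=O(r^{-a})$ for every $a<1/2$.
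\end{lemma}
\pf Put $\tau(r)=\int_{S^2\times S^1}\tr h$. The trace of the quadratic term in
(\ref{eq:h}) is at most $-C^{-1}|\nabla h|^2$, so
\[ r^2\tau''\geq C^{-1}\|\nabla h\|^2-Ce^{-\delta r}. \]
The primitive $r\tau'-\tau$ of $r\tau''$ is bounded. Hence
$\int^\infty\|\nabla h\|^2\,dr/r<\infty$. As $\nabla^2h$ is bounded, it follows
that
\[ \mu(\rho):=\sup_{r\geq\rho}|\nabla h|\to0\quad\mbox{as }\rho\to\infty. \]

Put $\psi(\rho)=\mu(\rho)^2+e^{-\delta\rho}$. By (\ref{eq:h}),
$|\Delta h|\leq C\psi(\rho)$ on $r\geq\rho$. Split $h=h_0(r)+h^\perp$, where
$h_0(r)\in V_0$ and $h^\perp$ is orthogonal to $V_0$. We have
$r^2|h_0''|\leq C\psi(\rho)$ and $h_0'\to0$, so $r|h_0'|\leq C\psi(\rho)$ on
$r\geq\rho$.

On the complement of $V_0$ we have $L\geq3/4$, so
$\|h^\perp(\rho)\|\leq C\mu(\rho)$. Comparison in (\ref{eq:ode}), with
$j_0=1/2$, gives
\[ \|h^\perp(r)\|\leq C\mu(\rho)(\rho/r)^{1/2}+C\psi(\rho)\qquad(r\geq\rho). \]
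Now apply (\ref{eq:ell}) to $h-h_0(r_*)$, for $r_*\geq N\rho$ and $N\geq3$. We
obtain
\[ \mu(N\rho)\leq C\big(N^{-1/2}+\mu(\rho)\big)\mu(\rho)+Ce^{-\delta\rho}, \]
with $C$ independent of $N$ and $\rho$. Fix a large $N$. Then
$\mu(N\rho)\leq\frac12\mu(\rho)+Ce^{-\delta\rho}$ for all large $\rho$, so
$\mu(\rho)=O(\rho^{-a})$ for some $a>0$.

If $|\nabla h|=O(r^{-a})$ then $\Delta h=O(r^{-2a})$. Lemma~\ref{lem:lin}
improves the exponent $a$ to any number less than $\min(2a,1/2)$. Repeating
this proves the lemma. \qed

The metric can contain a term of order $r^{-1/2}$, which would suggest an error
$O(r^{-3/2})$ in Theorem~\ref{th:asym}. We now show that this term comes from a
holomorphic automorphism of $B$, so that it does not affect the gauge
equivalence class of the connection.

\medskip
\noindent{\em Proof of Theorem~\ref{th:asym}.} Let $p$ be a complex gauge
transformation that preserves $\bar\partial_B$, with $p^{\pm1}$ and all their
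derivatives bounded. We may replace $(A_0,h)$ by $(p^{-1}\cdot A_0,\,p^*hp)$.
The new connection still differs from $B$ by an exponentially small term, so
(\ref{eq:h}) continues to hold. We make two such replacements.

By Lemma~\ref{lem:decay}, $\Delta h=O(r^{-4/5})$. So Lemma~\ref{lem:lin} gives
\[ h=h_\infty+r^{-1/2}h_{1/2}+O(r^{-4/5}), \]
with the same bound for the gradient of the remainder. Here $h_\infty$ is
parallel and takes values in $\exp(i\g)$. The first replacement, with
$p=h_\infty^{-1/2}$, makes the leading term equal to $1$.

After this, $h_{1/2}=\lim r^{1/2}\log h$ takes values in $i\g$. It lies in
$V_{1/2}$, where $q=\pm1$. So $h_{1/2}=\nu+\nu^*$, where $\nu$ is the
$\g^c$-valued component with $q=-1$. This component is holomorphic along $S^2$,
since it lies in the lowest eigenspace on a sum of line bundles of degree one.
On it the operator $\nabla_r-i\nabla_\theta$ is $\partial_r+1/2r$. Hence
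$r^{-1/2}\nu$ is holomorphic for $B$. The second replacement uses
$p=\exp(-r^{-1/2}\nu)$.

The resulting metric $\tilde h$ satisfies
$|\tilde h-1|+|\nabla\tilde h|=O(r^{-4/5})$. By (\ref{eq:h}),
$\Delta\tilde h=O(r^{-8/5})$. Apply Lemma~\ref{lem:lin} with $a=5/4$. The terms
with $j=0$ and $j=1/2$ must be $1$ and $0$, so $\tilde h=1+O(r^{-1})$. Now read
(\ref{eq:h}) as a linear equation for $\tilde h-1$, with coefficients bounded in
every $C^l$. The Schauder estimates show that all derivatives of $\tilde h-1$
are $O(r^{-1})$.

Let $p=h_\infty^{-1/2}\exp(-r^{-1/2}\nu)$ be the combined replacement. Polar
decomposition gives
\begin{equation}\label{eq:u}
 g_Ac^{-1}p=u\,\tilde h^{1/2},
\end{equation}
where $u$ is an isomorphism of $G$-bundles. Then
$u^{-1}\cdot A=\tilde h^{1/2}\cdot(p^{-1}\cdot A_0)=B+a$, where $a$ and all its
derivatives are $O(r^{-1})$ in the metric (\ref{eq:met}). In the Euclidean
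metric this says that $|\nabla^l_Ba|=O(r^{-2-l})$. \qed

\noindent{\em Remark.} This proof used finite energy only through the
conclusions of Lemma~\ref{lem:hol}. So an anti-self-dual connection over $X$
has finite energy exactly when its Euclidean curvature tends to zero and its
holonomy converges at infinity.

\begin{cor}
Let $(A,\Phi)$ solve $*F_A=d_A\Phi$ outside a ball in $\R^3$, with structure
group $G$ and $F_A\in L^2$. For large $r$ there is a gauge in which
\[ A=\beta_\kappa+O(r^{-2}),\qquad \Phi=\xi-\frac{\kappa}{2r}+O(r^{-2}), \]
for some $\xi,\kappa\in\mathfrak t$ with $e^{2\pi\kappa}=1$. The $l$th
derivatives of the errors are $O(r^{-2-l})$. All norms here are Euclidean.
\end{cor}
\pf Regard the monopole as an anti-self-dual connection independent of
$\theta$. The argument of Lemma~\ref{lem:hol}, applied to $|\Phi|$, shows that
$\Phi$ is bounded at infinity. After rescaling $\R^3$ we may assume that
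$\|\Phi\|_\op\leq1/4$ there. Then $\Phi=-\frac1{2\pi}\log M$, and we can
represent the holonomy at infinity by $\xi$ with $\|\xi\|_\op\leq1/4$. Restrict
the gauge of Theorem~\ref{th:asym} to $\theta=0$. In it
$M=\exp(-2\pi(\xi-\kappa/2r))+O(r^{-2})$, with the corresponding bounds on
derivatives. Take logarithms and undo the rescaling. \qed

\subsection{Framings at infinity.}

\noindent{\em Proof of Theorem~\ref{th:based}.} Let $A$ be a periodic
instanton, and work over the half-cylinder $w=\infty$. The scattering frames
there form a $Z$-torsor. Their boundary values are exactly the trivialisations
along the axis in which $f_A(\infty)=\xi$. By Theorem~\ref{th:homeo}, $\Hol_*$
is therefore the set of isomorphism classes of pairs consisting of an instanton
and a scattering frame over $w=\infty$. It suffices to give a natural
$Z$-equivariant bijection from these frames to the framings at infinity.

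Fix a scattering frame $g$, that is, a point of $Q$ over $\infty$. The
isomorphism $u$ of (\ref{eq:u}) becomes a unitary frame over the half-cylinder.
In it $\Phi\to\xi$, while $A_r$ and its $\theta$-derivatives are $O(r^{-2})$. So
$u$ is asymptotic to a unique framing at infinity. In particular framings
exist, and they also form a $Z$-torsor.

We claim that the unitary factor in the polar decomposition of $g$ is
asymptotic to a framing. Since $h_\infty$ commutes with $\kappa$, equation
(\ref{eq:u}) gives
\[ u^{-1}g=(1+o(1))\,r^{-i\kappa/2}\ell,\qquad
 \ell=h_\infty^{1/2}e^\sigma\in Z^c. \]
Use the parabolic subgroup of $Z^c$ defined by $\kappa$ to write
$\ell=\ell_1\ell_2k$. Here $k\in Z$, the factor $\ell_2$ is positive Hermitian
and commutes with $\kappa$, and $r^{-i\kappa/2}\ell_1r^{i\kappa/2}\to1$. Then
$u^{-1}g=E_rP_rk$, where $E_r\to1$ and $P_r=r^{-i\kappa/2}\ell_2$ is positive.

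Let $E_rP_r=k_rP_r'$ be the polar decomposition. The matrix
$k_r^{-1}E_r=P_r'P_r^{-1}$ has positive eigenvalues. So every limit point of
$k_r$ is a unitary matrix with non-negative eigenvalues, and hence $k_r\to1$.
The unitary factor of $g$ is $uk_rk$, which proves the claim.

The framing obtained in this way depends only on $g$. Multiplying $g$ on the
right by an element of $Z$ multiplies its unitary factor by the same element. We
thus have a natural equivariant map between two $Z$-torsors, which must be a
bijection. \qed

\end{document}
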